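\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\V}{\mathcal V}
\newcommand{\ar}{\rightarrowtail}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The depinning exponent for Lipschitz percolation above tilted planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an interface in $\Z^{d+1}$ which starts from a tilted plane and advances until an open Lipschitz surface stops it. It has an effective velocity, which is continuous and is positive precisely beyond the critical probability of Lipschitz percolation. In every dimension and for every nonzero slope we prove that this velocity vanishes linearly, as predicted by Tang, Kardar and Dhar, and that the critical probability is a locally bi-Lipschitz function of the tilt. For $d=1$ we show that slope zero is exceptional: there the critical response to a tilt has an exponent strictly larger than one, contrary to the classical prediction.
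\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} 60K35, 82B43, 82C24, 82C27

\noindent\textbf{Keywords:} Lipschitz percolation, depinning, critical exponent, effective velocity

\section{Introduction and main results}

Lipschitz percolation, introduced in \cite{DDGHS} and studied further in \cite{GH}, asks for a Lipschitz surface made of open sites. Such surfaces are the barriers that pin driven interfaces in random media \cite{DDS}. Drewitz, Scheutzow and Wilke-Berenguer \cite{DSW} required the surface to lie above a tilted plane, and found the order of the critical probability in high dimension and at extreme tilt. Their motivation was the cell problem of homogenization, which asks for the effective velocity of an interface of given slope. An open surface only shows that this velocity is zero. Here we determine how the interface starts to move when the surface disappears.

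Let every site $x=(\bar x,x_{d+1})$ of $\Z^{d+1}$ be \emph{closed} with probability $q\in(0,1)$ and \emph{open} otherwise, independently. We write $\omega$ for the configuration and $\P_q$ for its law. A function $F:\Z^d\to\Z$ is \emph{Lipschitz} if its values at nearest neighbors differ by at most one, and \emph{open} if its graph consists of open sites. For a slope $a\in(-1,1)^d$ put
\[
q_L(a):=\sup\big\{q:\ \P_q\big(\text{there is an open Lipschitz $F$ with } F(\bar x)\ge\lfloor a\cdot\bar x\rfloor\text{ for all }\bar x\big)=1\big\}.
\]
The critical probability $p_L(\alpha,d,\eta)$ of \cite{DSW} equals $1-q_L(\alpha\eta)$.

The interface starts from $u_0(\bar x)=\lfloor a\cdot\bar x\rfloor$ and evolves by
\begin{equation}\label{eq:dyn}
u_{t+1}(\bar x)=\begin{cases}u_t(\bar x)+1,&\text{if $(\bar x,u_t(\bar x))$ is closed, or $u_t(\bar y)\ge u_t(\bar x)+2$ for a neighbor $\bar y$},\\ u_t(\bar x),&\text{otherwise}.\end{cases}
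\end{equation}
Thus open sites are obstacles, $q$ plays the role of the driving force, and the pinned states are the open Lipschitz functions. This is a version of the directed percolation depinning model of Tang and Leschhorn \cite{TL}, the standard lattice model for the quenched KPZ class. Remark \ref{rem:TL} transfers our bounds to their update rule. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge1$. For $a\in(-1,1)^d$ and $q\in(0,1)$ the limit $H(a,q)=\lim_{t\to\infty}u_t(0)/t$ exists $\P_q$-a.s.\ and is deterministic. It is continuous in $(a,q)$, convex in $a$, and positive if and only if $q>q_L(a)$. Furthermore, for every $a\ne0$,
\begin{equation}\label{eq:main1}
H(a,q)\asymp q-q_L(a),\qquad\text{as }q\downarrow q_L(a),
\end{equation}
and
\begin{equation}\label{eq:main2}
H(sa,q_L(a))\asymp q_L(a)-q_L(sa)\asymp s-1,\qquad\text{as }s\downarrow1.
\end{equation}
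\end{theorem}

The symbol $\asymp$ means that the ratio of the two sides stays between positive constants. These can be chosen locally uniformly in $a\neq0$. In particular, for $\eta\ne0$ the map $\alpha\mapsto p_L(\alpha,d,\eta)$ is strictly increasing and locally bi-Lipschitz on $(0,1)$. The second result shows that the linear response \eqref{eq:main2} can fail at slope zero.

\begin{theorem}\label{thm:zero}
Let $d=1$. There are $C,\varepsilon>0$ such that for $0<|a|<1$,
\[
0<q_L(0)-q_L(a)\le H(a,q_L(0))\le C|a|^{1+\varepsilon}.
\]
\end{theorem}

Tang, Kardar and Dhar \cite{TKD} predicted that in such models the threshold depends on the slope, and that tilted interfaces form a separate universality class with velocity exponent $1$. Theorem \ref{thm:main} proves the dependence on the slope and the value of the exponent in all dimensions. Theorem \ref{thm:zero} separates the two classes for $d=1$. It also corrects part of the classical picture. Scaling theory gives $H(a,q_L(0))\approx|a|^{(z-\zeta)/(1-\zeta)}$, where $\zeta$ is the roughness exponent and $z$ the dynamic exponent, and for $d=1$ the predicted value was $z=1$, see \cite{A95}. Theorem \ref{thm:zero} is incompatible with this value, and agrees with the numerical estimate $z\approx1.1$ of \cite{MBMW}. We do not determine the exponents at slope zero, and the analogue of Theorem \ref{thm:zero} for $d\ge2$ remains open.

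The closest rigorous work is that of Bodineau and Teixeira \cite{BT}. They asked whether a sub-ballistic phase can lie between pinning and positive speed, and excluded it for a Lipschitz interface with $d=1$. Theorem \ref{thm:main} excludes it for \eqref{eq:dyn} in all dimensions and at all slopes. Criteria for positive speed in other random models are given in \cite{DS,FI}, and in periodic media the velocity obeys a square-root law \cite{DY}. For $d=1$ the function $q_L$ is the inverse of the edge speed of an oriented percolation model, and continuity and strict monotonicity of edge speeds are classical \cite{Dur}. Shape theorems and subcritical sharpness for the related orthant and half-orthant models appear in \cite{HS,Bee,BHH}.

The upper bound in \eqref{eq:main1} resembles the Lipschitz continuity of the time constant in supercritical percolation \cite{CD}. There a deleted edge can be bypassed locally. Here a path that loses one unit of height may never rejoin its old route, so we move the unexplored environment instead of repairing the path. The lower bound uses a shift as well, extending an idea of Durrett \cite{Dur} for the edge speed. Our two multiscale arguments borrow the exclusion of straight runs from Aizenman and Burchard \cite{AB}. All proofs rely on a path representation of \eqref{eq:dyn}, and do not cover the quenched Edwards--Wilkinson equation.

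Section \ref{sec:aux} gives the path representation and constructs $H$. Section \ref{sec:bounds} states the individual lower and upper bounds, some of them more precise than Theorem \ref{thm:main}, and deduces both theorems. Section \ref{sec:proofs} proves these bounds.

\section{Notation and auxiliary results}\label{sec:aux}

Let $e_1,\dots,e_{d+1}$ be the standard basis and $\e:=e_{d+1}$. We call $x_{d+1}$ the height of $x$. The maximum norm is $|\cdot|$, and $B(x,r)$ is the set of sites within distance $r$ of $x\in\R^{d+1}$. Constants $c,C>0$ may change from line to line.

\begin{definition}
A \emph{path} $\pi=(\pi_0,\dots,\pi_n)$, of length $|\pi|=n$, consists of \emph{upward steps} $\e$, \emph{drops} $-\e$, and \emph{diagonal steps} $-\e\pm e_i$, $i\le d$. It is \emph{admissible} if every upward step starts at a closed site. We write $x\ar_t y$ if an admissible path of length at most $t$ leads from $x$ to $y$, and likewise for sets. For $a\in\R^d$ put
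\[
\phi_a(x):=x_{d+1}-a\cdot\bar x,\qquad Z_t^a:=\max\{\phi_a(y):\ 0\ar_t y\}.
\]
\end{definition}

These are essentially the $\lambda$-paths of \cite{DDGHS,DSW}. Erasing loops preserves admissibility.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $x_{d+1}-y_{d+1}\ge\|\bar x-\bar y\|_1$, then $x$ is joined to $y$ by a path of length $x_{d+1}-y_{d+1}$ made of $\|\bar x-\bar y\|_1$ diagonal steps and of drops.
\item[(b)] $Z^a_t$ does not change if drops are not counted in the length.
\item[(c)] For $a\in(-1,1)^d$, the set $S_t:=\{x:x_{d+1}\le u_t(\bar x)\}$ equals $\{x:S_0\ar_t x\}$, and $u_t(0)$ has the law of $\lfloor Z_t^a\rfloor$.
\item[(d)] One has $0<q_L(a)<1$. Both $\sup_tu_t(0)$ and $\sup_tZ_t^a$ are a.s.\ finite if $q<q_L(a)$, and a.s.\ infinite if $q>q_L(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), follow a given path by a second one which copies the diagonal steps, ignores the drops, and copies an upward step only when both are at the same site. It stays in the same column as the first, and is never below it.

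The rule \eqref{eq:dyn} keeps neighboring heights within distance two. Hence $u_{t+1}(\bar x)$ is the maximum of $u_t(\bar x)+\mathbf 1\{(\bar x,u_t(\bar x))\text{ closed}\}$ and of the numbers $u_t(\bar y)-1$ over the neighbors $\bar y$. This map is monotone, and it adds to $S_t$ exactly the sites reachable in one admissible step. So $u_t(0)\ge k$ if and only if $\phi_a$ increases by at least $k$ along some admissible path of length at most $t$ ending at $k\e$. Now (c) follows from translation invariance and the symmetry
\begin{equation}\label{eq:rev}
\pi\text{ is admissible for }\omega\iff(-\pi_n,\dots,-\pi_0)\text{ is admissible for }x\mapsto\omega(-x-\e).
\end{equation}

By monotonicity, $u_t$ increases to the lowest open Lipschitz function above $u_0$ if there is one, and to $+\infty$ otherwise. Existence has probability $0$ or $1$ by ergodicity of the vertical shift. The result on inverted pyramids in \cite[Proposition 2.2]{DSW} gives $q_L(a)>0$, and counting Lipschitz functions on a line gives $q_L(a)\le2/3$.
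\end{proof}

We call an event increasing if closing sites favors it. We use the FKG inequality, Russo's formula, and the BK inequality. The last is also needed in its form for unions, see \cite{BK} and \cite[Section 4]{Kes}: for increasing events with finite witnesses,
\begin{equation}\label{eq:BK}
\P_q\Big(\bigcup_kA_{k,1}\circ\dots\circ A_{k,n}\Big)\le\P_q^{\otimes n}\Big(\bigcup_kA_{k,1}\times\dots\times A_{k,n}\Big),
\end{equation}
where $\circ$ denotes disjoint occurrence. Different pieces of a self-avoiding path use disjoint sets of closed sites.

Put $E(t,w,\delta):=\{B(0,\delta t)\ar_tB(tw,\delta t)\}$, and define the set of attainable velocities by
\[
\V_q:=\Big\{w\in\R^{d+1}:\ \limsup_{t\to\infty}\P_q(E(t,w,\delta))=1\text{ for all }\delta>0\Big\}.
\]
This is a closed subset of $[-1,1]^{d+1}$ containing $0$.

\begin{lemma}[Iterating a likely move]\label{lem:iter}
Let $y\in\Z^{d+1}$, $r,t,N\in\N$ and $m=3(d+1)r$. Suppose that with $\P_q$-probability at least $1-N^{-2}$ one has $0\ar_ty$ inside $B(0,r)$. Then there are $\rho\in[1-1/N,1]$ and $v\in\{-\e\pm e_1\}$ such that, for
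\[
w=\frac{\rho Ny+mv}{Nt+m}
\]
and every $\varepsilon>0$, the probability that $0\ar_TB(Tw,\varepsilon T)$ fails decays exponentially in $T$. In particular $w\in\V_q$.
\end{lemma}

\begin{proof}
The vectors $-\e\pm e_1$ are orthogonal and of length $\sqrt2$, so one of them, $v$, has Euclidean distance at least $1$ from $\R y$. The tubes $jmv+\R y+[-r,r]^{d+1}$, $j\ge0$, are then disjoint. Round $j$ starts on the axis of tube $j$. In it we move by $Ny$ if the $N$ consecutive translates of the given event all occur, and then in any case by $mv$. The rounds are independent, succeed with a common probability $\rho\ge1-1/N$, and take at most $Nt+m$ steps each. Apply Hoeffding's inequality.
\end{proof}

\begin{proposition}\label{prop:H}
For $a\in\R^d$ define $H(a,q):=\max_{w\in\V_q}\phi_a(w)$. Let $\varepsilon>0$ and $w\in\V_q$. For all $q'$ in a neighborhood of $q$, the probabilities
\[
\P_{q'}\big(0\ar_TB(Tw,\varepsilon T)\text{ fails}\big)\qquad\text{and}\qquad\P_{q'}\big(|Z_T^a-TH(a,q)|>\varepsilon T\big)
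\]
decay exponentially in $T$.
\end{proposition}

By Borel--Cantelli, $Z_T^a/T$ and $u_T(0)/T$ converge to $H(a,q)$ almost surely. The freedom in $q'$ shows that $H$ is continuous in $q$. From the definition of $Z_T^a$, it is nondecreasing in $q$, convex in $a$, invariant under signed permutations of the coordinates of $a$, and satisfies
\begin{equation}\label{eq:Lipa}
|H(a,q)-H(b,q)|\le|a-b|.
\end{equation}
Lemma \ref{lem:basic}(d) and continuity give $H(a,q)=0$ for $q\le q_L(a)$.

\begin{proof}[Proof of Proposition \ref{prop:H}]
\textit{Step 1: Lower deviations.} Given $\delta$ and $N$, choose $t\ge1/\delta$ with $\P_q(E(t,w,\delta))>1-N^{-2}$. This persists for $q'$ near $q$. Using Lemma \ref{lem:basic}(a) at both ends of the path, we obtain the hypothesis of Lemma \ref{lem:iter} at $q'$, with $|y-tw|\le C\delta t$ and with time and radius $\lceil(1+C\delta)t\rceil$. The resulting velocity is within $C(\delta+1/N)$ of $w$. This proves the first claim, and with a maximizing $w$ it bounds the lower deviations of $Z_T^a$.

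\textit{Step 2: Straight fast paths are rare.} The compact set $\mathcal W=\{w\in[-1,1]^{d+1}:\phi_a(w)\ge H(a,q)+\varepsilon\}$ misses $\V_q$. So there are $\delta,\rho>0$ and an integer $t_0\ge1/\delta$ with $\P_q(E(t,w,4\delta))\le1-\rho$ for all $w\in\mathcal W$ and $t\ge t_0$.

The velocity of a path is its displacement divided by its length. Call a path of length $Kt$ \emph{fast} if its velocity $v$ is in $\mathcal W$. Call it \emph{straight} if each of its $K$ consecutive blocks of length $t$ has velocity within $\delta/K$ of $v$. Let $G_t$ be the event that a self-avoiding admissible straight fast path starts in $[0,Kt)^{d+1}$. Approximate its starting point within $\delta t$, and $v$ within $\delta/K$ by some $w\in\mathcal W$, using finite nets. The $K$ blocks then witness disjointly $K$ prescribed translates of $E(t,w,4\delta)$. Hence
\[
\P_q(G_t)\le(CK/\delta)^{2d+2}(1-\rho)^K,\qquad t\ge t_0.
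\]
Define $\eta$ by $2\cdot3^{d+1}\eta^\varepsilon=1/2$, and fix $K$ such that this bound is below $\eta$. Let $J=\lceil2K^3/(\varepsilon\delta^2)\rceil$ and $t_j=K^jt_0$. For $q'$ near $q$ we still have $\P_{q'}(G_{t_j})<\eta$ for all $j<J$.

\textit{Step 3: Every path is straight at some scale.} Let $\pi$ be a self-avoiding admissible path from $0$ whose length $n$ is a multiple of $t_J$. Let $v_j(i)$ be the velocity of the block of length $t_j$ containing step $i$. These are successive conditional averages, so by orthogonality
\[
\sum_{j<J}\frac1n\sum_{i=1}^n\|v_j(i)-v_{j+1}(i)\|_2^2\le2.
\]
On a block of length $t_{j+1}$ which is not straight, the summand has average at least $\delta^2/K^3$. So for some $j<J$, at most a fraction $\varepsilon$ of these blocks fails to be straight. If $\phi_a(\pi_n)>(H(a,q)+C\varepsilon)n$, with a suitable $C=C(a)$, then at least a fraction $\varepsilon$ of them is straight and fast.

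Consecutive blocks start in equal or adjacent cubes of side $t_{j+1}$. By a union bound and BK, such a $\pi$ exists with $\P_{q'}$-probability at most
\[
\sum_{j<J}(2\cdot3^{d+1}\eta^\varepsilon)^{n/t_{j+1}}\le J2^{-n/t_J}.
\]
If $T$ is large and $Z_T^a>(H(a,q)+2C\varepsilon)T$, then removing fewer than $t_J$ steps from an optimal self-avoiding path leaves such a $\pi$ with $cT\le n\le T$. Since $\varepsilon$ is arbitrary, this completes the proof.
\end{proof}

\section{Bounds on the Effective Velocity}\label{sec:bounds}

Throughout this section $a\in(-1,1)^d$.

\subsection{Lower Bounds for $H(a,q)$}

\begin{proposition}[General bound]\label{prop:lower}
For every $a$, including $a=0$, and every $q\ge q_L(a)$,
\[
H(a,q)\ge\frac{q-q_L(a)}{1-q_L(a)}.
\]
\end{proposition}

If $q_L(b)<q_L(a)$, this and \eqref{eq:Lipa} give $q_L(a)-q_L(b)\le H(b,q_L(a))\le|a-b|$. Therefore
\begin{equation}\label{eq:LipqL}
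|q_L(a)-q_L(b)|\le|a-b|.
\end{equation}

\begin{proposition}[Dependence on the slope]\label{prop:slope}
\begin{enumerate}
\item[(a)] If $a\ne0$, then $q_L(a)<q_L(0)$.
\item[(b)] For each $q_1<q_L(0)$ there is $\kappa>0$ such that, whenever $q_L(a)\le q<q_1$ and $s\ge1$,
\[
H(sa,q)\ge H(a,q)+\kappa(s-1).
\]
\end{enumerate}
\end{proposition}

\subsection{Upper Bounds for $H(a,q)$}

\begin{proposition}[General bound]\label{prop:upper}
For each $q_1<q_L(0)$ there is $C<\infty$ such that, for all $a$ and $0<q\le q'\le q_1$,
\[
H(a,q')-H(a,q)\le C\log(q'/q).
\]
\end{proposition}

For almost every tilt, the linear law holds with a prefactor.

\begin{proposition}[Exact asymptotics]\label{prop:ae}
Let $a\ne0$. For Lebesgue-almost every $s\in(0,1/|a|)$, the ratio $H(sa,q)/(q-q_L(sa))$ has a positive finite limit as $q\downarrow q_L(sa)$.
\end{proposition}

\begin{proposition}[Slope zero]\label{prop:zero}
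For $d=1$ there are $C,\varepsilon>0$ with $H(a,q_L(0))\le C|a|^{1+\varepsilon}$ for all $a$.
\end{proposition}

The theorems follow from these statements. Propositions \ref{prop:H} and \ref{prop:lower} give the qualitative part of Theorem \ref{thm:main} and the lower bound in \eqref{eq:main1}. For $a\ne0$, Proposition \ref{prop:slope}(a) lets us choose $q_1\in(q_L(a),q_L(0))$, and Proposition \ref{prop:upper} gives the upper bound. Next, with $q=q_L(a)$ and $s>1$ close to $1$, we have $\kappa(s-1)\le H(sa,q)\le s-1$. In particular $q_L(sa)<q$, and so
\[
q-q_L(sa)\le H(sa,q)\le C\log\big(q/q_L(sa)\big).
\]
Together with \eqref{eq:LipqL} this proves \eqref{eq:main2}. Theorem \ref{thm:zero} combines Propositions \ref{prop:lower}, \ref{prop:slope}(a) and \ref{prop:zero}.

\begin{remark}\label{rem:TL}
In the Tang--Leschhorn automaton $\tilde u$ with parallel update (see \cite{MBMW}), a site moves as in \eqref{eq:dyn}, except that it waits while it is two units ahead of a neighbor. If $\tilde u_0=u_0$, then $\tilde u_t\le u_t\le\tilde u_{4t}$. So the lower and upper velocities of $\tilde u$ lie in $[H/4,H]$, and they have the same threshold and the same critical orders.

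The first inequality is monotonicity. For the second, let $z\in S_t\setminus S_{t-1}$ and put $g(z)=3t+z_{d+1}-u_0(\bar z)\le4t$, with $g=0$ on $S_0$. The sites $z-\e$ and $z-2\e\pm e_i$ have smaller $g$. Unless $z-\e$ is closed, so does one of the sites $z+\e\pm e_i$. By induction, $\tilde u$ reaches $z$ by time $g(z)$.
\end{remark}

\section{Proofs}\label{sec:proofs}

We write $\omega^z$ and $\omega_z$ for the configuration $\omega$ with the site $z$ made closed and open, respectively.

\subsection{Lower Bounds for $H(a,q)$}

Closing one well-chosen site of the advancing front is as good as raising the whole future of the interface by one unit. Each time step offers a new set of such sites. The next lemma makes this precise.

\begin{lemma}[A differential inequality]\label{lem:diff}
Let $N\in\N$ and $\mu\in(0,1)$, and let $g:\N_0\to\R$ have increments in $[0,\mu]$. Put $\Psi=\max_{t\le N}(u_t(0)-g(t))$, and let $\sigma$ be the first maximizer. Then
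\[
(1-q)\frac{d}{dq}\E_q[\Psi]\ge(1-\mu)\,\E_q[\sigma;\ \sigma<N].
\]
\end{lemma}

\begin{proof}
Let $A_t=S_t\setminus S_{t-1}$, with $S_{-1}=\emptyset$. Every site of $A_{t+1}$ is reached in one step from $A_t$. Revealing $A_0,\dots,A_{t-1}$ in turn therefore determines $S_0,\dots,S_t$, and leaves the sites of $U:=\Z^{d+1}\setminus S_{t-1}$ independent with their original law. Since $U+\e\subset U$, the restrictions to $U$ of $\omega$ and of $\omega':=\omega(\cdot+\e)$ have the same conditional law.

Fix $t<N$. Let $\Gamma$ be the set of paths $\pi$ in $U$ which start in $A_t$, end at a site $h\e$, and satisfy $s:=t+|\pi|\le N$. Give such a path the value $h-g(s)+(1-\mu)\mathbf 1\{s<N\}$. For a configuration $\xi$ on $U$, let $M(\xi)$ be the maximum of $\max_{s\le t}(u_s(0)-g(s))$ and of the values of the $\xi$-admissible paths in $\Gamma$. Apart from $\xi$, this depends only on the revealed sites. Hence $\E_q[M(\omega)]=\E_q[M(\omega')]$.

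If $\sigma>t$, then $u_\sigma(0)\e\in A_\sigma$ because $g$ is nondecreasing. This site is reached by an admissible path through $A_t,\dots,A_\sigma$, which belongs to $\Gamma$. So in all cases
\[
M(\omega)\ge\Psi(\omega)+(1-\mu)\mathbf 1\{t<\sigma<N\}.
\]

On the other hand, let $\pi\in\Gamma$ be admissible for $\omega'$, with starting point $z$. An upward step from $z$ followed by $\pi+\e$ is admissible for $\omega^z$. In $\omega^z$ we thus have $u_{s+1}(0)\ge h+1$, and hence also $u_s(0)\ge h$. So $\Psi(\omega^z)$ is at least the value of $\pi$. As $\Psi$ is increasing,
\[
M(\omega')\le\Psi(\omega)+\sum_{z\in A_t}\big(\Psi(\omega^z)-\Psi(\omega)\big).
\]
Take expectations and sum over $t<N$. The sets $A_t$ are disjoint, and $\Psi$ depends on finitely many sites, so Russo's formula gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $q_L(a)<q_0<q_1$ and $H_i=H(a,q_i)$. We claim that
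\begin{equation}\label{eq:incr}
H_1\ge H_0+(1-H_1)\frac{q_1-q_0}{1-q_0}.
\end{equation}
We may assume $H_1<1$. Choose $\mu\in(H_1,1)$. Let $\lambda_0\in(0,H_0)$, or $\lambda_0=0$ if $H_0=0$. In both cases $\sup_t(u_t(0)-\lambda_0t)=\infty$ holds $\P_{q_0}$-a.s. For $q\in[q_0,q_1]$ and $T\in\N$ put
\[
\lambda(q)=\min\Big\{\mu,\ \lambda_0+(1-\mu)\frac{q-q_0}{1-q_0}\Big\},\qquad g_q(t)=\lambda(q)\min\{t,T\}+\mu(t-T)^+.
\]
Let $f(q)=\E_q[\Psi]$, where $\Psi$ is built from $g_q$. The function $f$ is continuous and piecewise polynomial. By Lemma \ref{lem:diff}, outside a finite set,
\[
f'(q)\ge\frac{1-\mu}{1-q}\E_q[\sigma;\sigma<N]-\lambda'(q)\E_q[\sigma]\ge-\frac N{1-q_0}\P_q(\sigma=N).
\]
Moreover $\P_q(\sigma=N)\le\P_{q_1}(u_N(0)\ge\mu(N-T))$, which decays exponentially in $N$. Integrate, and let first $N$ and then $T$ tend to infinity. Monotone convergence gives
\[
\E_{q_1}\Big[\sup_t\big(u_t(0)-\lambda(q_1)t\big)\Big]\ge\E_{q_0}\Big[\sup_t\big(u_t(0)-\lambda_0t\big)\Big]=\infty.
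\]
By Proposition \ref{prop:H} this forces $\lambda(q_1)\le H_1<\mu$. Letting $\mu\downarrow H_1$ and $\lambda_0\to H_0$ proves \eqref{eq:incr}.

Rewrite \eqref{eq:incr} as $1-H_0\ge(1-H_1)\big(1+\frac{q_1-q_0}{1-q_0}\big)$, and multiply along finer and finer partitions of $[q_0,q_1]$. This yields $1-H_0\ge(1-H_1)(1-q_0)/(1-q_1)$. Finally let $q_0\downarrow q_L(a)$.
\end{proof}

Call a self-avoiding admissible path of length $n\ge1$ \emph{$\kappa$-slow} if its final height minus its initial height exceeds $-\kappa n$.

\begin{lemma}[Ballistic descent]\label{lem:descent}
Suppose that $H(a,q)=0$ for some $a\ne0$. Then there are $q'>q$, $\kappa\in(0,1]$ and $C<\infty$ such that
\begin{equation}\label{eq:descent}
\P_{q'}(\text{a $\kappa$-slow path of length $n$ starts at }0)\le C\exp(-\kappa n),\qquad n\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=\max\{\alpha\ge0:H(-\alpha e_1,q)=0\}$. Symmetry and convexity give $\gamma\ge|a|>0$, and diagonal paths give $\gamma\le1$. Put $\phi(x)=x_{d+1}+\gamma x_1$. Then $\phi\le0$ on $\V_q$, and $|\phi(x)|\le2|x|$.

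Let $M=\lceil(4d+10)/\gamma\rceil$. A \emph{piece} is an admissible path that ends on first reaching distance $ML$ from its start. It is \emph{bad} if its change of height exceeds $-L$. Let $\mathcal E_L$ be the event that a bad piece starts in $B(0,L)$. In Steps 1 and 2 we show that $\P_q(\mathcal E_L)\to0$, by assuming the contrary and constructing a velocity with $\phi>0$.

\textit{Step 1: Two moves.} By symmetry, with probability at least $\P_q(\mathcal E_L)/(2d)$ there is a bad piece from some $x\in B(0,L)$ to some $x'$ with $x_1'-x_1=|\bar x'-\bar x|$. It gains $ML$ in the first coordinate or in height, so $\phi(x'-x)\ge(\gamma M-1)L$. Cover the possible $x'$ by a bounded number of balls of radius $L$, and select the likeliest one. By Lemma \ref{lem:basic}(a), adding at most $(d+2)L$ steps at each end makes both endpoints deterministic. Put $M'=M+2d+4$. We obtain $\beta>0$ and, for infinitely many $L$, a site $y_L$ with
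\[
\phi(y_L)\ge L,\qquad\P_q\big(0\text{ is joined to $y_L$ by an admissible path in }B(0,M'L)\big)\ge4\beta.
\]

Let $\delta=\beta/(6M')$. By maximality of $\gamma$ there is $w\in\V_q$ with $\phi(w)+\delta w_1>0$, and necessarily $w_1>0$. Apply Proposition \ref{prop:H} with $T=\lceil5M'L/w_1\rceil$ and small $\varepsilon$, followed by Lemma \ref{lem:basic}(a). For large $L$ this gives a site $z_L$ with first coordinate at least $4M'L$ such that
\[
\phi(z_L)\ge-\beta L,\qquad\P_q\big(0\text{ is joined to $z_L$ by an admissible path in }B(0,C_0L)\big)\to1.
\]
Here $C_0\ge M'$ is an integer independent of $L$.

\textit{Step 2: Combining the moves.} Fix $N$ with $(N-1)\beta>12(d+1)C_0$. Perform $n$ rounds as follows. Check whether the move $y_L$ is available from the current site. If so, make it, unless it has already been made $k=\lceil2\beta n\rceil$ times. Then move by $z_L$, without checking.

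The first coordinate grows by at least $3M'L$ per round, so the checks concern disjoint boxes and are independent. For large $n$, at least $k$ of them succeed with probability $1-N^{-2}/2$ or more. The moves $z_L$ start from at most $(n+1)^2$ possible sites. For large $L$ they are therefore all available with probability $1-N^{-2}/2$ or more.

So Lemma \ref{lem:iter} applies with $y=ky_L+nz_L$, $r=2nC_0L$, and $t$ the cardinality of $B(0,r)$. Since $\phi(y)\ge\beta nL$, it yields $w'\in\V_q$ with
\[
(Nt+m)\phi(w')\ge(N-1)\beta nL-12(d+1)nC_0L>0.
\]
This contradiction shows that $\P_q(\mathcal E_L)\to0$.

\textit{Step 3: A Peierls argument.} Define $\eta$ by $2(2M+1)^{d+1}\eta^{1/(4M)}=1/2$. The event $\mathcal E_L$ is local, so we can fix $L$ and $q'>q$ with $\P_{q'}(\mathcal E_L)<\eta$. Cut a self-avoiding admissible path of length $n$ from $0$ into $k$ pieces and an incomplete remainder. Then $k+1\ge n/(2ML+1)^{d+1}$.

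Record the cubes of side $L$ in which the pieces start. By BK, the probability that some such path has $k$ pieces, at least $k/(4M)$ of them bad, is at most $2^{-k}$. Any other path with $k$ pieces descends by at least $\frac34kL-\frac14kL-ML$. This gives \eqref{eq:descent} for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slope}]
\textit{(a)} Apply Lemma \ref{lem:descent} at $q=q_L(a)$. By Borel--Cantelli, $\sup_tZ_t^0$ is $\P_{q'}$-a.s.\ finite. Hence $q_L(a)<q'\le q_L(0)$.

\textit{(b)} By \eqref{eq:LipqL}, $H(b,q_1)=0$ for all small $b$. Lemma \ref{lem:descent} and monotonicity show that
\begin{equation}\label{eq:unif}
\text{\eqref{eq:descent} holds for all $q'\le q_1$, with $\kappa$ and $C$ depending only on $d$ and $q_1$.}
\end{equation}
By continuity we may assume $q>q_L(a)$, so that $H(a,q)>0$. Take a self-avoiding optimal path for $Z_T^a$, with length $n$ and endpoint $y$. Since $Z_n^a=Z_T^a$, we have $n/T\to1$ almost surely. For large $T$ the path is thus not $\kappa$-slow, and $-a\cdot\bar y=Z_T^a-y_{d+1}\ge\kappa n$. Therefore $Z_T^{sa}\ge Z_T^a+(s-1)\kappa n$. Divide by $T$.
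\end{proof}

\subsection{Upper Bounds for $H(a,q)$}

By \eqref{eq:unif}, admissible paths cross nearly horizontal surfaces quickly and from top to bottom. Damage along such a surface can then be offset by shifting the environment below it. To handle the rare places where the crossing takes long, we draw the surfaces through exactly those places.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $q\le q_1$, $Z=Z_T^a$ and $\Delta_z=Z(\omega)-Z(\omega_z)$. By Russo's formula, $q\frac d{dq}\E_q[Z]=\sum_z\E_q[\Delta_z]$. So it suffices to prove
\begin{equation}\label{eq:goal}
\sum_z\E_q[\Delta_z]\le CT,
\end{equation}
with $C$ depending only on $d$ and $q_1$. Only closed sites of $B(0,T)$ contribute.

\textit{Step 1: Scales and ranks.} Take $\kappa$ from \eqref{eq:unif}. For $R=1,2,4,\dots$ let $\mathcal B_R$ be the set of $z\in B(0,T)$ at which a $\kappa$-slow path with length in $(R/2,R]$ starts or ends. The event $\{z\in\mathcal B_R\}$ depends only on sites within $R$ steps of $z$, forward or backward. By \eqref{eq:unif} and \eqref{eq:rev} its probability is at most $\rho_R:=C\exp(-\kappa R/2)$. Each closed site of $B(0,T)$ lies in $\mathcal B_1$, and a.s.\ in only finitely many $\mathcal B_R$. Call the largest such $R$ its \emph{scale}.

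Define a strict partial order by
\[
z\succ z'\iff z_{d+1}-z'_{d+1}>\tfrac\kappa2\|\bar z-\bar z'\|_1.
\]
Fix $R$. The \emph{rank} of $z\in\mathcal B_R$ is the largest $k$ for which there is a chain $z_1\succ\dots\succ z_k=z$ in $\mathcal B_R$. Let $\mathcal A_k$ be the antichain of sites of rank $k$, and let $N_R$ be the number of nonempty $\mathcal A_k$.

\textit{Step 2: The cost of one antichain.} Fix $k$ and a nonempty antichain $A\subset B(0,T)$. Put
\[
h(x)=\min_{z\in A}\Big(x_{d+1}-z_{d+1}+\tfrac\kappa2\|\bar x-\bar z\|_1\Big),\qquad U=\{x:h(x)<-2R\}.
\]
Then $h=0$ on $A$, and $h(x)<0$ exactly if $x\prec z$ for some $z\in A$. Ranks in $\{h\ge0\}$ are therefore determined by $\mathcal B_R\cap\{h\ge0\}$. If all of $A$ has rank $k$, the sites of $\mathcal B_R\cap\{h<0\}$ automatically have larger rank. Since $h$ changes by at most $2$ in a step, the event $\{\mathcal A_k=A\}$ depends only on the sites outside $U$.

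For $b\in\N_0$, consider pairs of admissible paths $\pi'$ from $0$ to some $x$, and $\pi''$ from some $y$ to some $y'$. We require that the upward steps of $\pi'$ start in $\{h>0\}$, that those of $\pi''$ start in $U$, and that
\[
y_{d+1}-x_{d+1}+\|\bar y-\bar x\|_1\le b,\qquad|\pi'|+\|\bar y-\bar x\|_1+|\pi''|\le T.
\]
Let $Y_b$ be the maximum of $\phi_a(y')$ over these pairs, so that $0\le Y_0\le Y_b\le T+b$. By Lemma \ref{lem:basic}(a) and (b),
\begin{equation}\label{eq:Y0}
Y_0(\omega)\le Z(\omega_z)\qquad\text{for all }z\in A.
\end{equation}
Define $\tilde\omega(x)=\omega(x-b\e)$ for $x\in U$, and $\tilde\omega=\omega$ elsewhere. Since $U-b\e\subset U$, the configurations $\tilde\omega$ and $\omega$ have the same law given the sites outside $U$. If $(\pi',\pi'')$ is allowed for $Y_b(\tilde\omega)$, then $(\pi',\pi''-b\e)$ is allowed for $Y_0(\omega)$. Hence $Y_b(\tilde\omega)\le Y_0(\omega)+b$, and
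\begin{equation}\label{eq:shift}
\E_q[Y_b-Y_0;\ \mathcal A_k=A]\le b\,\P_q(\mathcal A_k=A).
\end{equation}

Now let $\pi$ be a self-avoiding optimal path for $Z$. It visits every $z$ with $\Delta_z>0$. Suppose that $\pi_i\in A$ has scale $R$. No $\kappa$-slow path longer than $R$ starts or ends at $\pi_i$. So for $n>R$, as far as these sites exist,
\[
h(\pi_{i-n})\ge\kappa n/2,\qquad h(\pi_{i+n})\le-\kappa n/2.
\]
In particular $\pi$ visits at most $3R$ sites of $A$. Let $n_0=\lceil5R/\kappa\rceil$. Deleting the steps between times $\max\{i-n_0,0\}$ and $\min\{i+n_0,|\pi|\}$ leaves a pair allowed for $Y_{2n_0}$. Thus $Z\le Y_{2n_0}$. With \eqref{eq:Y0} we obtain, whether or not such an $i$ exists,
\[
\sum_{z\in A\text{ of scale }R}\Delta_z\le3R\,(Y_{2n_0}-Y_0).
\]
Apply \eqref{eq:shift}, and sum over $A$ and $k$. This gives
\begin{equation}\label{eq:scale}
\E_q\Big[\sum_{z\text{ of scale }R}\Delta_z\Big]\le CR^2\,\E_q[N_R].
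\end{equation}

\textit{Step 3: The number of antichains.} For all $s>0$ one has $\sum_{y\prec0}\exp(sy_{d+1})\le C_1s^{-d-1}$. A chain in $B(0,T)$ descends by at most $2T$. So the number of chains of $k+1$ sites in $B(0,T)$ is at most
\[
(2T+1)^{d+1}\exp(2sT)\,(C_1s^{-d-1})^k.
\]
If $N_R>(2R+1)k$, then $\mathcal B_R$ contains such a chain with height gaps exceeding $2R$. By independence, a given chain of this kind lies in $\mathcal B_R$ with probability at most $\rho_R^{k+1}$. Choosing $s=(2C_1\rho_R)^{1/(d+1)}$, we get
\[
\P_q\big(N_R>(2R+1)k\big)\le Q2^{-k},\qquad Q:=(2T+1)^{d+1}\rho_R\exp(2sT).
\]
Consequently
\[
\E_q[N_R]\le(2R+1)\sum_{k\ge0}\min\{1,Q2^{-k}\}\le CR\log(1+Q)\le CRT\rho_R^{1/(d+1)}.
\]
Since $\sum_RR^3\rho_R^{1/(d+1)}<\infty$, summing \eqref{eq:scale} over $R$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ae}]
Work on a compact interval of values of $s$. There $Q(s):=q_L(sa)$ is decreasing and bi-Lipschitz by Theorem \ref{thm:main}. Put $f_h(s)=H((s+h)a,Q(s))/h$. By convexity, $f_h$ decreases to a limit $f$ as $h\downarrow0$, and $f>0$ by Proposition \ref{prop:slope}. By \eqref{eq:Lipa} and Proposition \ref{prop:upper}, $f_h$ is Lipschitz with constant $C/h$.

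By Egorov's theorem, almost every $s$ is a density point of a compact set on which $f_h\to f$ uniformly, and on which $f$ is therefore continuous. This set contains points $s-h+o(h)$, so $f_h(s-h)\to f(s)$. In other words, $H(sa,Q(s-h))/h\to f(s)$. For almost every $s$ also $(Q(s-h)-Q(s))/h\to|Q'(s)|>0$. The limit is thus $f(s)/|Q'(s)|$.
\end{proof}

From now on $d=1$ and $q=q_L(0)$, and we omit the index $q$. We will show that a path which loses little height has to turn back at a positive fraction of all scales. We first need crossing estimates, in the spirit of those for oriented percolation in \cite{DTT}.

A \emph{strip path} for $[0,L]$ is an admissible path in $[0,L]\times\Z$ with no upward step in the two boundary columns. Adjacent strips are thus independent. We use the following quantities, all defined with strip paths for $[0,L]$.
\begin{itemize}
\item $X_L$ is the largest height in column $L$ reachable from $(0,0)$.
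\item $G_L$ is the largest height reachable from $[0,L]\times\{0\}$.
\item $R_L$ is the least $r$ such that all paths from $(0,0)$ stay at heights $\le r$, and all those ending at $(L,X_L)$ stay at heights $\ge-r$. In particular $|X_L|\le R_L$.
\item $W(L)$ is the least integer $W$ such that $[0,L]\times[0,W]$ is crossed from left to right with probability at least $1/2$. Clearly $1\le W(L)\le L$.
\end{itemize}
Call $L=2^j$ a \emph{record} if $W(2^{-i}L)\le2^{-i/4}W(L)$ for $0\le i\le j$.

\begin{lemma}\label{lem:strip}
For all $L$ and $k\ge1$,
\[
\E[X_L]\le0,\qquad\E[X_L^-]\le4W(L),\qquad\P\big(\max\{G_L,R_L\}\ge kW(L)\big)\le C\exp(-ck).
\]
Moreover, at least $J/12-C$ of the numbers $2,4,\dots,2^J$ are records.
\end{lemma}

\begin{proof}
Crossing consecutive strips optimally produces a random walk with step law $X_L$. Below $q_L(0)$ this walk is bounded above, so its mean is nonpositive. The mean is continuous in the parameter, since $X_L$ lies between $-L$ and the first nonnegative height at which the row is entirely open. Hence $\E[X_L]\le0$.

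Write $W=W(L)$. Among $k$ stacked disjoint boxes of height $W$, none is crossed with probability at most $2^{-k}$. Using drops we get $\P(X_L\le-k(W+1))\le2^{-k}$, and so $\E[X_L^-]\le4W$. Using two boxes in each of two adjacent strips, and $(3/4)^2>1/2$, we also get $W(2L)\le8W$.

Let $\beta$ be the probability that a strip path crosses $[0,L]\times[0,34W]$ from bottom to top. Consider a left-right crossing at heights $[-W,0]$, a climb from $-W$ to $33W$, and a left-right crossing at heights $[32W,33W]$. Joined by drops, they give $X_L\ge32W$. By FKG,
\[
32W\cdot\beta/4\le\E[X_L^+]\le\E[X_L^-]\le4W.
\]
Thus $\beta\le1/2$, and $\P(G_L\ge34kW)\le2^{-k}$ by independence of layers. If a path to $(L,X_L)$ goes below $-2kW$, then either $X_L\le-kW$ or it climbs from $-2kW$ to $-kW$. This proves the tail bound.

Next we use the argument of \cite{Dur} to bound the variance. As in Lemma \ref{lem:basic}, $X_L$ is the minimum of $F(L)$ over Lipschitz $F$ on $\{0,\dots,L\}$ with $F(0)\ge0$ that are open in the interior columns. Reveal the columns from left to right. In column $j$, $0<j<L$, reveal last the lowest site $(j,h)$ which such an $F$ can reach given the earlier columns. Let $B\subset(h,\infty)$ be the set of the other reachable open heights.

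For a set $A$, let $Y_A$ be the minimum of $F(L)$ over Lipschitz $F$ on $\{j,\dots,L\}$ with $F(j)\in A$ that are open strictly between $j$ and $L$. The state of $(j,h)$ changes the conditional mean of $X_L$ by
\[
\E\big[(Y_B-Y_{\{h\}})^+\big]\ge\E\big[(Y_{(h,\infty)}-Y_{\{h\}})^+\big]=\E[Y_{(h,\infty)}]-\E[Y_{[h,\infty)}]=1,
\]
where $B$ and $h$ are held fixed. Hence $\operatorname{Var}X_L\ge q(1-q)(L-1)$, and the tail bound gives $W(L)\ge c\sqrt L$.

So $f(j)=\log_2W(2^j)-j/4$ satisfies $f(J)\ge J/4-C$. Its running maximum increases only at records, and each time by at most $3$. The count of records follows.
\end{proof}

\begin{lemma}[Crossing a strip costs height]\label{lem:cost}
There are $c>0$ and a power of two $K$ such that $\E[X_{L/K}]\le-cW(L)$ for every record $L\ge K$.
\end{lemma}

\begin{proof}
Write $\ell=L/K$ and $W=W(L)$. Cross $K$ consecutive strips of width $\ell$ optimally. The path stays within $\sum_i|X^{(i)}|+\max_iR^{(i)}$ of height $0$, where the $(X^{(i)},R^{(i)})$ are independent copies of $(X_\ell,R_\ell)$. By minimality of $W$, this quantity is at least $W/2$ with probability at least $1/2$. Since $L$ is a record, Lemma \ref{lem:strip} gives
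\[
W/4\le K\,\E|X_\ell|+CK^{-1/4}(\log K)\,W.
\]
Fix $K$ so large that this implies $\E|X_\ell|\ge W/(8K)$. If $\E[X_\ell]\le-W/(16K)$, we are done. Otherwise $\E[X_\ell^+]\ge W/(32K)$, and the tail bound provides $c_1>0$ and $C_1\in\N$, independent of $L$, with
\[
\P(X_\ell\ge c_1W,\ R_\ell\le C_1W)\ge c_1.
\]
A \emph{$k$-loop} is a strip path from a boundary site to the site $kW$ above it which goes at most $C_1W$ below its start. Such a path can be built from alternating crossings that each gain $\lceil c_1W\rceil$. By reflection and FKG, a $k$-loop from a given boundary site of a strip of width $\ell$ exists with probability at least some $\rho_k>0$ independent of $L$.

Let $\mathcal L$ be the event that $R_\ell\le C_1W$ and that the strip $[0,\ell]$ contains a $k$-loop from $(\ell,3C_1W)$. The first condition depends on sites of height at most $C_1W$, and the second on higher sites. So $\P(\mathcal L)\ge c_1\rho_k$.

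Condition on the strip $[0,\ell]$. The conditional mean of $X_{2\ell}-X_\ell$ is always at least $\E[X_\ell]$. With probability at least $\rho_{4C_1}$, the strip $[\ell,2\ell]$ contains a $4C_1$-loop from $(\ell,X_\ell)$. On $\mathcal L$, the two loops then lead to $(\ell,kW)$, and we cross the second strip from there. If there is no such loop, we cross it from $(\ell,X_\ell)$. So on $\mathcal L$ the conditional mean is at least $\rho_{4C_1}(k-C_1)W-8W$, which exceeds $W$ for a large fixed $k$. Altogether
\[
0\ge\E[X_{2\ell}]\ge2\,\E[X_\ell]+c_1\rho_kW.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
For a power of two $s$, cut a path from the origin into \emph{$s$-steps}, each running from a column in $s\Z$ to the first visit of another such column, and an incomplete remainder. Let $N_s$ be the number of complete $s$-steps. Then $sN_s$ is nonincreasing in $s$, and is at most the length of the path.

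\textit{Step 1: Straight runs lose height.} Let $M$ be a large power of two and $L\ge KM$ a record. Put
\[
W=W(L),\qquad\ell=L/K,\qquad s=\ell/M,\qquad b=M\ell.
\]
By Lemmas \ref{lem:strip} and \ref{lem:cost} there are $\theta,\beta>0$, independent of $L$ and $M$, with $\E[\exp(\theta X_\ell/W)]\le\exp(-2\beta)$. Since $W(2s)\le(2/M)^{1/4}W$, we can fix $M$, independently of $L$, such that
\[
\E[\exp(\theta G_{2s}/W)]\le\exp(\beta),\qquad\exp(\theta+\beta-\beta M)\le1/32.
\]
A $b$-step consists of at least $M^2$ of the $s$-steps. Call it \emph{straight} if there are exactly $M^2$. Cut a straight $b$-step at its first and last visits to the columns in $\ell\Z$. This yields $M$ crossings of strips of width $\ell$, and $M$ strip paths for strips of width $2s$.

Consider self-avoiding admissible paths from $0$ with $n$ straight $b$-steps and $r<n$ further complete $s$-steps. Their horizontal itinerary is a word of length less than $2n$ in four letters, so there are at most $16^n$ itineraries. Fix one, and apply \eqref{eq:BK}, the union being over the heights at the cutting times. Because of drops, starting a piece higher never lowers the height it can reach. So the largest final height is stochastically dominated by a sum of $Mn$ copies of $X_\ell$ and $Mn+r+1$ copies of $G_{2s}$, all independent. It is at least $-nW$ with probability at most
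\[
\exp\big(\theta n-2\beta Mn+\beta(Mn+n)\big)\le32^{-n}.
\]
By Borel--Cantelli, almost surely, for all large $n$,
\begin{equation}\label{eq:runs}
\text{every self-avoiding admissible path from $0$ with $n$ straight $b$-steps has $r\ge n$ or ends below $-nW$.}
\end{equation}

\textit{Step 2: Accumulating over scales.} We may assume $H(a,q)>0$. Let $(x,h)$ be the endpoint of a self-avoiding optimal path for $Z_T^a$. Then $h\ge-|ax|$. Since $H(0,q)=0$, we also have $h\le Z_T^0=o(T)$, and hence
\begin{equation}\label{eq:ax}
|ax|\ge TH(a,q)-o(T)\qquad\text{a.s.}
\end{equation}
Take a record $L\ge KM$ for which $b\le1/(4|a|)$, and let $T$ be large. We claim that $r\ge n$ for this path. If $n<N_b/2$, then $r\ge N_b-n>n$. Otherwise $n\ge|x|/(2b)-1/2\ge|ax|\ge-h$. In that case $n$ is large by \eqref{eq:ax}, and \eqref{eq:runs} gives the claim.

Now $N_s=M^2n+r\le(M^2+1)r$ and $N_b\le n+r/(M^2+1)$. Therefore $M^2N_b\le N_s-r/(M^2+1)$, which gives
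\[
bN_b\le\big(1-(M^2+1)^{-2}\big)\,sN_s.
\]
By Lemma \ref{lem:strip}, there are at least $c\log(1/|a|)-C$ such records with disjoint intervals $[s,b)$. Multiply the corresponding inequalities, and use $|x|\le b(N_b+1)$ for the largest $b$. We obtain $|x|\le C|a|^\varepsilon T+1/|a|$ for a constant $\varepsilon>0$. By \eqref{eq:ax}, $H(a,q)\le C|a|^{1+\varepsilon}$.
\end{proof}

\end{document}
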